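\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{obs}[thm]{Observation}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem*{keywords}{Key words and phrases}
\newtheorem*{subject}{Mathematical subject classification (2020)}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\s}{\mathbb{S}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\Spec}{\operatorname{Spec}}

\title{The stable Nash problem for unirational varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

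\begin{abstract}
We show that for every closed smooth manifold $M$ the product $M\times\s^2$ is the real locus of a smooth projective unirational variety. The variety is a conic bundle over a projective space. It is defined over $\Q$, has a parametrization of degree two, and is rational over $\Q(i)$. The statement fails with $\s^1$ in place of $\s^2$. The same method gives unirational models, with no additional factor, of all homotopy spheres of dimension at least $9$ which bound parallelizable manifolds.
\end{abstract}

\begin{keywords}
Real algebraic variety, Nash conjecture, unirational variety, conic bundle, algebraic approximation, exotic sphere.
\end{keywords}

\begin{subject}
14P05, 14P25, 14M20.
\end{subject}

\section{Introduction}
By a \emph{variety} we mean a reduced quasi-projective scheme over a field, which is $\Q$ unless stated otherwise. Thus a smooth variety is smooth at its complex points as well as at its real ones. Manifolds are of class $\mathcal C^\infty$ and non-empty, but need not be connected.

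By the theorem of Nash and Tognoli \cite{Nash,Tognoli}, every closed manifold is the real locus of a smooth projective real variety. Nash \cite[p.~421]{Nash} asked whether the variety can be chosen rational when the manifold is connected. For smooth projective varieties the answer is negative, and it remains so for the wider classes of unirational and rationally connected varieties. Comessatti \cite{Comessatti} excluded the orientable surfaces of genus at least two, Koll\'ar \cite{KollarII,KollarIII,KollarIV} excluded most orientable $3$-manifolds, and Viterbo and Eliashberg excluded all negatively curved manifolds of dimension at least three (see \cite{Kharlamov}). The known general positive results change the setting. Benedetti and Marin \cite{BM} and Mikhalkin \cite{Mikhalkin} use differentiable blow-ups and blow-downs, and Koll\'ar \cite{KollarNP} uses non-projective threefolds. Among smooth projective threefolds, Seifert manifolds have been realized on uniruled varieties by Huisman and Mangolte \cite{HM}, and some of them on rationally connected varieties by Catanese and Mangolte \cite{CM}. Koll\'ar \cite[Section 2]{KollarII} asked for examples in higher dimensions.

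Here we solve the stable form of Nash's problem for unirational varieties, in which the manifold may be multiplied by a sphere. For uniruled varieties this form of the problem is trivial, as one can multiply any model by a quadric. Such a product is rationally connected only if the model already was. We show that nevertheless a single factor $\s^2$ removes every obstruction, in every dimension.

Call a smooth projective geometrically integral variety $X$ over $\Q$, of dimension $d$, \emph{quadratically rational} if
\begin{enumerate}
    \item there is a dominant rational map $\PP^d\dashrightarrow X$ of degree two defined over $\Q$,
    \item $X$ becomes rational over $\Q(i)$.
\end{enumerate}
Such a variety is unirational over $\R$ and rational over $\C$, and its rational points are Zariski dense. We say that $X$ is a \emph{model} of a manifold if the whole real locus $X(\R)$ is diffeomorphic to it.

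Our main result is the following:

\begin{thm}\label{thm_main}
For every closed manifold $M$ of dimension $n$, the product $M\times\s^2$ has a quadratically rational model $X$. Moreover, $X$ admits a morphism onto $\PP^{n+1}$ whose generic fibre is a smooth conic.
\end{thm}

For instance, the product of $\s^2$ with an orientable surface of any genus is the real locus of a unirational fourfold. The degree two cannot be lowered in this generality, since a smooth projective variety which is rational over $\R$ has connected real locus. We do not decide whether, for connected $M$, a model rational over $\R$ can be found.

The same argument applies to spheres of higher dimension and to manifolds with boundary:

\begin{thm}\label{thm_boundary}
Let $W$ be a compact manifold, with or without boundary, and let $k\geq 3$. Then $\partial(W\times D^k)$, with corners rounded, has a quadratically rational model $X$. If $k\geq 4$, then $X$ can be chosen with $X(\Q)$ dense in $X(\R)$.
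\end{thm}

In particular $M\times\s^3$ always has a model with dense rational points. That $M$ has some model over $\Q$ is a theorem of Ghiloni and Savi \cite{GS}, which we use.

We also obtain models of manifolds which are not given as products:

\begin{thm}\label{thm_links}
Let $m\geq 1$ and let $g\in\C[x_1,\dots,x_m]$ vanish at the origin and have an isolated critical point there. If $J\geq 4$, then the link of the singularity
\begin{equation*}
    g(x)+z_1^2+\dots+z_J^2=0
\end{equation*}
has a quadratically rational model $X$. If $J\geq 5$, then $X$ can be chosen with $X(\Q)$ dense in $X(\R)$.
\end{thm}

\begin{cor}\label{cor_spheres}
Every homotopy sphere of dimension at least $9$ which bounds a parallelizable manifold has a quadratically rational model with dense rational points.
\end{cor}

The variety in Theorem \ref{thm_main} is given by an equation $y_1^2+y_2^2=f$ over a rational variety whose real locus contains $M\times\R$ as an open subset. For the rationality theory of related threefolds see \cite{BW,BP}. The issue is unirationality. It is not known for a general $f$ of high degree, and Hilbert's seventeenth problem would supply it only with a number of squares growing with $n$. We therefore approximate $f$ within the functions of the form $P^2+q$, where $q$ is a fixed quadratic polynomial, positive on a small ball. This does not restrict the topology, and it forces a rational multisection to exist. Unirationality then follows as in the classical criterion of Enriques.

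Finally, the sphere in Theorem \ref{thm_main} is the smallest possible. This is a consequence of Koll\'ar's work:

\begin{prop}\label{prop_sharp}
Let $\Sigma$ be a closed connected orientable surface of genus at least two. Let $X$ be a smooth projective real threefold with a morphism onto a real surface which is rational over $\C$, the general fibres being rational curves. Then $X(\R)$ is not diffeomorphic to $\Sigma\times\s^1$.
\begin{proof}
Suppose that it is. By \cite[Theorem 1.1]{KollarIII}, when the real locus of such a threefold is orientable, each of its components is a connected sum of copies of $\PP^3(\R)$ and $\s^1\times\s^2$ with a manifold $N$. Here $N$ is either a connected sum of lens spaces, or is Seifert fibred over a surface $F$ which is a sphere, a torus or non-orientable.

The group $G=\pi_1(\Sigma)\times\Z$ is not cyclic, and having a non-trivial centre it is not a proper free product. So $\Sigma\times\s^1$ itself is Seifert fibred over such a surface $F$. A regular fibre generates a cyclic normal subgroup of $G$. It lies in the factor $\Z$, because $\pi_1(\Sigma)$ has no non-trivial cyclic normal subgroup. As $\pi_1(\Sigma)$ is torsion-free, the classes of the multiple fibres lie in that factor too. Dividing by all the fibres we get $\pi_1(F)\cong\pi_1(\Sigma)\times H$ with $H$ cyclic. It follows that $F$ has negative Euler characteristic, so $\pi_1(F)$ has trivial centre. Hence $H$ is trivial and $F\cong\Sigma$, a contradiction.
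\end{proof}
\end{prop}

\section{Preliminaries}
We begin with a way of discarding closed subsets without leaving the affine category.

\begin{obs}\label{obs_affine}
Let $Y$ be an affine variety and let $T\subset Y$ be Zariski closed. Then $Y\setminus T$ has an affine open subset which contains all of its real points.
\begin{proof}
If $g_1,\dots,g_l$ generate the ideal of $T$, take $\{g_1^2+\dots+g_l^2\neq 0\}$.
\end{proof}
\end{obs}

Ghiloni and Savi \cite{GS} prove that every closed $n$-manifold is diffeomorphic to a $\Q$-nonsingular $\Q$-algebraic subset of $\R^{2n+1}$. The Zariski closure of such a set over $\Q$ has no further real points, and is smooth of dimension $n$ at each real point. By Observation \ref{obs_affine} their result takes the following form:

\begin{thm}[\cite{GS}]\label{thm_GS}
Every closed manifold of dimension $n$ is diffeomorphic to $V(\R)$ for some smooth affine variety $V$ over $\Q$ of pure dimension $n$.
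\end{thm}

We will need the Weierstrass theorem with control at infinity:

\begin{lem}\label{lem_approx}
Let $B\subset\A^m$ be a smooth closed subvariety and let $p$ be a smooth compactly supported function on $B(\R)$. Then $p$ is a limit of functions of the form
\begin{equation*}
    \frac{G(z)}{(1+z_1^2+\dots+z_m^2)^e},\qquad G\in\Q[z_1,\dots,z_m],\quad e\geq 0,
\end{equation*}
the convergence being uniform on all of $B(\R)$ and $\mathcal C^1$ on compact subsets.
\begin{proof}
Extend $p$ to a smooth compactly supported function on $\R^m$. Through stereographic projection it becomes a smooth function on $\s^m\subset\R^{m+1}$. Approximate the latter in the $\mathcal C^1$ topology by polynomials with rational coefficients, and pull them back to $\R^m$.
\end{proof}
\end{lem}

Lastly, a compact real locus is not changed by smooth compactification:

\begin{lem}\label{lem_compact}
Let $Y$ be a smooth geometrically integral variety with $Y(\R)$ compact, and let $Y\rightarrow\PP^N$ be a morphism. Then $Y$ is a dense open subset of a smooth projective variety $X$ such that the morphism extends to $X$ and $X(\R)=Y(\R)$.
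\begin{proof}
Take the closure of the graph in a product of projective spaces and resolve its singularities without altering the smooth locus \cite{Hironaka}. Since $X$ is smooth and $X\setminus Y$ has smaller dimension, $Y(\R)$ is dense in $X(\R)$. Being compact, it is also closed.
\end{proof}
\end{lem}

\section{Unirational families of Stiefel varieties}
In this section $B$ is a smooth integral affine variety equipped with a birational morphism $\pi:B\rightarrow\A^N$, where $N\geq 1$. We fix integers $r\geq 1$ and $J\geq 2r$. We write $\Sym_r$ for the space of symmetric $r\times r$ matrices and $I$ for the identity matrix. Theorems \ref{thm_main} and \ref{thm_boundary} use only the case $r=1$.

\begin{defi}
For a smooth mapping $A:B(\R)\rightarrow\Sym_r(\R)$ put
\begin{equation*}
    E(A):=\{(x,Z)\in B(\R)\times\Mat_{J\times r}(\R):Z^\top Z=A(x)\}.
\end{equation*}
We call $A$ \emph{admissible} if $E(A)$ is compact and non-empty, and $0$ is a regular value of the mapping $(x,Z)\mapsto Z^\top Z-A(x)\in\Sym_r(\R)$.
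\end{defi}

Manifolds of this form are familiar from the theory of actions of orthogonal groups, see \cite{HirzMayer,Davis}. We will show that each of them has a quadratically rational model. The algebraic input is the following standard fact.

\begin{lem}\label{lem_stiefel}
Let $K$ be a field of characteristic zero, let $U$ be a non-degenerate quadratic space over $K$ of dimension greater than $r$, and let $A\in\Sym_r(K)$ be invertible. The variety $S$ of $r$-tuples of vectors of $U$ with Gram matrix $A$ is smooth and geometrically integral. If $S(K)\neq\emptyset$, then $S$ is rational over $K$.
\begin{proof}
The Gram matrix mapping is a submersion at linearly independent tuples, so $S$ is smooth. By Witt's theorem and the assumption on the dimension, the connected group $\mathrm{SO}(U)$ acts transitively on $S$ over an algebraic closure. This gives the first claim.

For the second one we use induction on $r$, and we may assume that $A$ is diagonal. Let $v$ be the first vector of a $K$-point of $S$. The first vector $z$ of an arbitrary point of $S$ lies on the smooth quadric $Q=\{\langle z,z\rangle=\langle v,v\rangle\}$, which is rational by projection from $v$. On the dense open subset of $Q$ where $\langle z-v,z-v\rangle\neq 0$, the reflection along $z-v$ exchanges $z$ and $v$. Applying it to the remaining vectors, we see that $S$ is birational to $Q\times S'$. Here $S'$ is the analogous variety of $(r-1)$-tuples in $v^\perp$, and it has a $K$-point.
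\end{proof}
\end{lem}

The main step is that an admissible mapping can always be brought to a very special algebraic form.

\begin{prop}\label{prop_form}
Let $A$ be admissible. After composing $\pi$ with a translation defined over $\Q$, one can find positive rational numbers $a,b$, an affine open subset $B_1\subset B$ with $B_1(\R)=B(\R)$, and an $r\times r$ matrix $P$ with entries in $\Q[B_1]$, such that
\begin{equation*}
    A_1:=P^\top P+qI,\qquad\text{where}\quad q:=a^2-b^2(\pi_1^2+\dots+\pi_N^2),
\end{equation*}
is admissible and $E(A_1)$ is diffeomorphic to $E(A)$.
\begin{proof}
Let $\Omega\subset B(\R)$ be the set on which $A$ is positive semidefinite. It is the projection of $E(A)$, so it is compact. Fix a compact neighbourhood $C$ of $\Omega$.

\emph{Choice of $q$.} The mapping $Z^\top Z-A(x)$ is a submersion at some point where it vanishes, so it attains the value $-tI$ for small $t>0$. Hence $A$ is positive definite on a non-empty open subset of $B(\R)$. Such a subset is Zariski dense in $B$. Let $U_0\subset\A^N$ be a dense Zariski open set such that $\pi^{-1}(U_0)\rightarrow U_0$ is an isomorphism. We can then find a rational point $x_0$ of $\pi^{-1}(U_0)$ at which $A$ is positive definite, and after a translation $\pi(x_0)=0$.

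Choose $\rho>0$ so small that the closed ball of radius $\rho$ about the origin lies in $U_0(\R)$, and that $A$ is positive definite on the compact set
\begin{equation*}
    D:=\{x\in B(\R):\|\pi(x)\|\leq\rho\}.
\end{equation*}
In particular $D\subset\Omega$. Choose a rational $a>0$ such that $A-a^2I$ is positive definite on $D$. We have $q\leq a^2$ everywhere and $q<a^2-b^2\rho^2$ outside $D$. Since $A$ is bounded on $C$, for a large rational $b$ we get
\begin{equation}\label{eq_q}
    q<-1\ \text{ on } B(\R)\setminus D,\qquad A-qI\ \text{ is positive definite on } C.
\end{equation}

\emph{A smooth solution.} Let $\chi:B(\R)\rightarrow[0,1]$ be a smooth function, equal to $1$ near $\Omega$ and supported in the interior of $C$. By (\ref{eq_q}) the formula
\begin{equation*}
    p:=\chi\sqrt{A-qI},
\end{equation*}
extended by zero, defines a smooth compactly supported mapping into $\Sym_r(\R)$. Put
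\begin{equation*}
    A_0:=p^\top p+qI=\chi^2A+(1-\chi^2)qI.
\end{equation*}
Near $\Omega$ we have $A_0=A$. If $x\notin\Omega$, then $q(x)<0$ and $v^\top A(x)v<0$ for some vector $v$, whence $v^\top A_0(x)v<0$. Therefore $A_0$ is admissible and $E(A_0)=E(A)$.

\emph{Approximation.} Apply Lemma \ref{lem_approx} to the entries of $p$, for some closed embedding of $B$ in an affine space. We obtain a matrix $P$ which is regular on the open set $B_1:=\{1+\sum z_j^2\neq 0\}$ of $B$, is as close to $p$ as we wish in the $\mathcal C^1$ sense on $C$, and satisfies $\|P-p\|<1$ on all of $B(\R)$ in the operator norm. Define $A_1$ as in the statement, and for $t\in[0,1]$ let $A_t:=(1-t)A_0+tA_1$.

Outside $C$ we have $p=0$, $\|P\|<1$ and $q<-1$, so all the matrices $A_t$ are negative definite there. Consequently all the sets $E(A_t)$ lie in one compact set $C\times\{\|Z\|\leq c\}$, with $c$ independent of the approximation. Transversality on a compact set is an open condition in the $\mathcal C^1$ topology. So if the approximation is good enough, then $0$ is a regular value of $Z^\top Z-A_t(x)$ for every $t$. The sets $E(A_t)$ are then the fibres of a proper submersion onto $[0,1]$, and by Ehresmann's theorem $E(A_1)$ is diffeomorphic to $E(A_0)$.
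\end{proof}
\end{prop}

\begin{thm}\label{thm_general}
If $A$ is admissible, then $E(A)$ has a quadratically rational model $X$ with the following properties:
\begin{enumerate}
    \item if $(r,J)=(1,2)$, then there is a morphism of $X$ onto $\PP^N$ whose generic fibre is a smooth conic,
    \item if $J\geq r+3$ or $(r,J)=(1,3)$, then $X(\Q)$ is dense in $X(\R)$.
\end{enumerate}
\begin{proof}
Take $A_1=P^\top P+qI$ from Proposition \ref{prop_form}. Let $Y\subset B_1\times\Mat_{J\times r}$ be the closed subscheme defined by $Z^\top Z=A_1(x)$. Then $Y(\R)=E(A_1)$, and by admissibility $Y$ is smooth of dimension
\begin{equation*}
    d:=N+\sum_{j=1}^r(J-j)
\end{equation*}
at each of its real points.

\emph{The model.} As noted in the preceding proof, an admissible mapping is positive definite somewhere, so $\det A_1$ is not identically zero. Let $Y'\subset Y$ be the open set where $\det A_1\neq 0$. It is smooth over a dense open subset of $B$, and its fibres are geometrically integral by Lemma \ref{lem_stiefel}. Hence $Y'$ is smooth and geometrically integral.

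At a real point of $Y\setminus Y'$ the matrix $Z$ has rank $l<r$. The real fibre through such a point is a Stiefel manifold of $l$-frames in $\R^J$, of dimension $\sum_{j=1}^l(J-j)$. So these points form a semialgebraic set of dimension less than $d$, and $Y'(\R)$ is dense in the manifold $Y(\R)$. Therefore the connected component $Y^\circ$ of the smooth locus of $Y$ which contains $Y'$ contains all of $Y(\R)$. Apply Lemma \ref{lem_compact} to $Y^\circ$ and to the morphism $(x,Z)\mapsto\pi(x)\in\A^N\subset\PP^N$. We obtain a smooth projective geometrically integral variety $X$, with a morphism to $\PP^N$, such that $X(\R)=E(A_1)\cong E(A)$.

\emph{Parametrizations.} The function field $K$ of $B$ is $\Q(\pi_1,\dots,\pi_N)$. The function field of $X$ is $K(S)$, where $S$ is the $K$-variety $\{Z^\top Z=A_1\}$. Let $L:=K(s)$, where $s^2=q$. This is a quadratic extension of $K$. It is the function field of the quadric
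\begin{equation*}
    s^2+b^2(\pi_1^2+\dots+\pi_N^2)=a^2,
\end{equation*}
which has a rational point, so $L$ is purely transcendental over $\Q$. As $J\geq 2r$, we can form the block matrices of size $J\times r$
\begin{equation*}
    \begin{bmatrix} P\\ sI\\ 0\end{bmatrix}\in S(L),
    \qquad\qquad
    \frac12\begin{bmatrix} A_1+I\\ i(A_1-I)\\ 0\end{bmatrix}\in S(K(i)).
\end{equation*}
By Lemma \ref{lem_stiefel} the field $K(S)\otimes_KL$, a quadratic extension of the function field of $X$, is purely transcendental over $L$, and hence over $\Q$. In the same way $K(S)\otimes_KK(i)$ is purely transcendental over $\Q(i)$. Thus $X$ is quadratically rational.

If $(r,J)=(1,2)$, then the generic fibre of $X\rightarrow\PP^N$ is a smooth projective curve birational to $y_1^2+y_2^2=A_1$. So it is a smooth conic.

\emph{Rational points.} Let $U_1\subset B_1$ be a dense Zariski open set on which $\det A_1\neq 0$ and $\pi$ is an open embedding. We identify it with its image in $\A^N$. Let $O\subset X(\R)$ be open and non-empty. After shrinking it, we may assume that it lies in $Y'(\R)$ over $U_1(\R)$. Its projection $O'\subset\R^N$ is open. It suffices to find a rational point $x\in O'$ whose fibre $Y'_x$ has a rational point. Indeed, that fibre is then smooth and rational over $\Q$ by Lemma \ref{lem_stiefel}, so its rational points are dense in its real locus, which meets $O$.

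By the Hasse--Minkowski theorem \cite[Chapter IV]{Serre}, a positive definite form over $\Q$ in at least four variables represents every positive rational number. Diagonalizing and using induction, we see that for $J\geq r+3$ every positive definite matrix in $\Sym_r(\Q)$ equals $Z^\top Z$ for some $Z\in\Mat_{J\times r}(\Q)$. In this case any rational $x\in O'$ will do.

Now let $(r,J)=(1,3)$. The rational points of the quadric above are Zariski dense in it, so there is a point $x_1\in U_1(\Q)$ at which $q$ is a square. Then $A_1(x_1)$ is a non-zero sum of two rational squares. By weak approximation in $\Q^N$, choose a rational $x\in O'$ which is $2$-adically so close to $x_1$ that $A_1(x)/A_1(x_1)$ is a square in $\Q_2$. The positive number $A_1(x)$ is then a sum of three squares in $\R$ and in $\Q_2$. The same holds in $\Q_\ell$ for every odd prime $\ell$, since the sum of three squares is isotropic there. By Hasse--Minkowski it is a sum of three rational squares.
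\end{proof}
\end{thm}

For links of singularities the base $B$ can be taken to be an affine space.

\begin{proof}[Proof of Theorem \ref{thm_links}]
For small $\varepsilon>0$ the link is cut out transversally in $\C^m\times\C^J$ by the equations
\begin{equation*}
    g(x)+z_1^2+\dots+z_J^2=0,\qquad \|x\|^2+\|z\|^2=\varepsilon^2,
\end{equation*}
see \cite[Corollary 2.9]{Milnor}. Write $z=\xi+i\eta$, and let $Z$ be the real matrix with columns $\xi$ and $\eta$. Then
\begin{equation*}
    \sum_j z_j^2=\|\xi\|^2-\|\eta\|^2+2i\langle\xi,\eta\rangle,\qquad \|z\|^2=\|\xi\|^2+\|\eta\|^2.
\end{equation*}
So an invertible linear change turns the three real equations of the link into $Z^\top Z=A(x)$, where
\begin{equation*}
    A(x):=\frac12
    \begin{bmatrix}
        \varepsilon^2-\|x\|^2-\operatorname{Re}g(x) & -\operatorname{Im}g(x)\\
        -\operatorname{Im}g(x) & \varepsilon^2-\|x\|^2+\operatorname{Re}g(x)
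    \end{bmatrix}.
\end{equation*}
This mapping is admissible on $\R^{2m}$, and Theorem \ref{thm_general} applies with $B=\A^{2m}$ and $r=2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_spheres}]
A standard sphere $\s^J$ is $E(A)$ for $B=\A^1$, $r=1$ and $A=1-x^2$. By \cite{KM}, the remaining homotopy spheres in question either have dimension $4k-1$ with $k\geq 3$, or are Kervaire spheres of dimension $4k+1$ with $k\geq 2$. By Brieskorn \cite{Brieskorn} they are, respectively, the links of
\begin{equation*}
    x_1^{6l-1}+x_2^3+z_1^2+\dots+z_{2k-1}^2\quad(l\geq 1)
    \qquad\text{and}\qquad
    x_1^3+z_1^2+\dots+z_{2k+1}^2.
\end{equation*}
In both cases there are at least five squares, so Theorem \ref{thm_links} applies.
\end{proof}

\section{Products with spheres}
To apply Theorem \ref{thm_general} to $M\times\s^2$ we have to place $M$ as a two-sided hypersurface in the real locus of a rational variety. A generic projection makes a model of $M$ birational to a hypersurface, but an embedded resolution of that hypersurface would change the topology of $M$. We use an affine modification instead, in the manner of N\'eron's smoothening process \cite[Chapter 3]{BLR}.

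\begin{lem}\label{lem_etale}
Let $V$ be a smooth affine variety of pure dimension $n$. There exist a normal integral affine variety $B'$, a birational morphism $B'\rightarrow\A^{n+1}$, and a morphism
\begin{equation*}
    \Phi:V\times\A^1\rightarrow B'
\end{equation*}
which is \'etale along $V\times\{0\}$ and restricts to a closed embedding of $V\times\{0\}$.
\begin{proof}
Let $\Lambda:=\Q[V]$, generated as an algebra by $\lambda_1,\dots,\lambda_m$. By Noether normalization $\Lambda$ is finite over a polynomial ring $R=\Q[t_1,\dots,t_n]$. Each component of $V$ has dimension $n$ and so dominates $\Spec R$. Hence $\Lambda$ is torsion-free over $R$.

Let $K_0$ be the fraction field of $R$. The algebra $\Lambda\otimes_RK_0$ is a finite product of finite separable extensions of the infinite field $K_0$, so it is generated by one element $\theta$, which we may take in $\Lambda$. Let $F\in R[T]$ be the minimal polynomial of $\theta$ with denominators cleared. It is separable, so $F'(\theta)$ is invertible in $\Lambda\otimes_RK_0$. Clearing denominators again, we find a non-zero $\delta\in R$ and polynomials $G_1,\dots,G_m,H\in R[T]$ such that in $\Lambda$
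\begin{equation*}
    G_j(\theta)=\delta\lambda_j,\qquad F'(\theta)H(\theta)=\delta.
\end{equation*}
Consider the ring
\begin{equation*}
    \Gamma:=R\left[T,\ \frac{G_1(T)}{\delta},\dots,\frac{G_m(T)}{\delta},\ \frac{F(T)H(T)}{\delta^3}\right]\subset R[T,\delta^{-1}]
\end{equation*}
and the homomorphism of $R$-algebras
\begin{equation*}
    \varphi:R[T,\delta^{-1}]\rightarrow\Lambda[u,\delta^{-1}],\qquad T\mapsto\theta+\delta^2u.
\end{equation*}
Since $F(\theta)=0$, Taylor's formula gives
\begin{equation}\label{eq_taylor}
    \varphi\left(\frac{G_j}{\delta}\right)\in\lambda_j+\delta u\,\Lambda[u],
    \qquad
    \varphi\left(\frac{FH}{\delta^3}\right)\in u+\delta u^2\Lambda[u].
\end{equation}
Thus $\varphi$ maps $\Gamma$ into $\Lambda[u]$. By (\ref{eq_taylor}) the image of $\Gamma$ in $\Lambda[u]/(u^2)$ contains $u$ and surjects onto $\Lambda$. So it is the whole of $\Lambda[u]/(u^2)$.

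Let $\Lambda_\alpha$ be the coordinate ring of a component of $V$. The element $\theta+\delta^2u$ of $\Lambda_\alpha[u]$ is transcendental over $R$, so $\Gamma\rightarrow\Lambda_\alpha[u]$ is injective. As $\Lambda_\alpha[u]$ is normal, this homomorphism extends to an injection of the normalization $\Gamma'$ of $\Gamma$. Put $B':=\Spec\Gamma'$. The inclusion $R[T]\subset\Gamma'$ defines a birational morphism $B'\rightarrow\A^{n+1}$, and the homomorphism $\Gamma'\rightarrow\Lambda[u]$ defines $\Phi$.

The homomorphism $\Gamma'\rightarrow\Lambda[u]/(u^2)$ is still surjective. Therefore $\Phi$ embeds $V\times\{0\}$ as a closed subvariety and is unramified along it. Moreover $\Phi$ is dominant on each component, so it induces injective homomorphisms of local rings. An injective unramified local homomorphism, essentially of finite type, from a normal noetherian local ring is \'etale \cite[Expos\'e I, Th\'eor\`eme 9.5]{SGA1}. Hence $\Phi$ is \'etale along $V\times\{0\}$.
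\end{proof}
\end{lem}

\begin{cor}\label{cor_collar}
Let $M$ be a closed manifold of dimension $n$. There exist a smooth integral affine variety $B$, a birational morphism $B\rightarrow\A^{n+1}$ and an open embedding $M\times\R\rightarrow B(\R)$.
\begin{proof}
By Theorem \ref{thm_GS} we may write $M=V(\R)$ and apply Lemma \ref{lem_etale}. The variety $B'$ is smooth at the image of every point at which $\Phi$ is \'etale. By Observation \ref{obs_affine} there is a smooth affine open subset $B\subset B'$ containing all smooth real points of $B'$. Near $M\times\{0\}$ the mapping $\Phi$ is then a local diffeomorphism into $B(\R)$. It is injective on the compact set $M\times\{0\}$, so it is an open embedding on $M\times(-\varepsilon,\varepsilon)$ for small $\varepsilon>0$.
\end{proof}
\end{cor}

The two remaining theorems follow by combining this with the previous section.

\begin{proof}[Proof of Theorems \ref{thm_main} and \ref{thm_boundary}]
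Write $W=\{h\geq 0\}$, where $h$ is a smooth function on a closed manifold $M$ and $0$ is a regular value of $h$. If $W$ is closed we take $M=W$ and $h=1$, and otherwise we take for $M$ the double of $W$. With corners rounded,
\begin{equation*}
    \partial(W\times D^k)\cong\{(w,u,y)\in M\times\R\times\R^{k-1}:\|y\|^2=h(w)-u^2\},
\end{equation*}
and this equation is transversal.

By Corollary \ref{cor_collar} we may regard $M\times\R$ as an open subset of $B(\R)$. The set $\Omega:=\{h(w)-u^2\geq 0\}$ is compact. Choose a smooth function $\kappa:B(\R)\rightarrow[0,1]$, equal to $1$ near $\Omega$ and with compact support in $M\times\R$, and put
\begin{equation*}
    A:=\kappa\cdot(h-u^2)-(1-\kappa).
\end{equation*}
This is a smooth function on $B(\R)$. It agrees with $h-u^2$ near $\Omega$ and is negative outside $\Omega$. So for $r=1$ and $J=k-1\geq 2$ it is admissible, and $E(A)\cong\partial(W\times D^k)$. Theorem \ref{thm_general} provides a quadratically rational model of this manifold, whose rational points are dense when $k\geq 4$. This proves Theorem \ref{thm_boundary}.

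For $W=M$ and $k=3$ the manifold is $M\times\s^2$, and we have $(r,J)=(1,2)$ and $N=n+1$. Theorem \ref{thm_general} then also gives the morphism onto $\PP^{n+1}$ required in Theorem \ref{thm_main}.
\end{proof}

\end{document}
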